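\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\wh}{\widehat}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\newtheorem*{remark}{Remark}

\title{Infrared bounds for the ice model and diffusive limit for the random walk along its arrows in $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{ice model} is the uniform distribution on those orientations of a lattice in which as many arrows enter each vertex as leave it. The arrows form an incompressible random flow. Physicists predict that its correlations are dipolar, so that its structure factor stays bounded at small wave vectors. In three and more dimensions, a random walk which follows the arrows should then be diffusive.

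We prove this infrared bound on $\Z^d$ for every $d\ge2$. In particular, the flux through a cross-section of the torus of side $L$ has variance $O(L^{d-2})$. For $d\ge3$ we deduce that the flow has a stationary stream tensor with moments of all orders less than $d$, and that the walk satisfies a quenched central limit theorem. For Pauling's hexagonal ice we show that the polarization in the basal plane has variance at most proportional to the volume.

The proof uses no small parameter. We fold the configuration along a mirror and split its odd part into independently oriented strands, which the mirror absorbs at a uniform rate. This controls one layer of the lattice. Reflection positivity then controls the sum over all layers.
\end{abstract}

\section{Introduction and background}

We treat two questions about the ice model. The first is static: how large are the long-wave fluctuations of the arrows? The second is dynamic: does a particle carried by the arrows move diffusively? Our answer to the first question settles the second.

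The paper is arranged as follows. The rest of this section describes the two problems and what was known about them. Section~\ref{s:results} states the results. In Section~\ref{s:operators} the transfer matrix is used to reduce the infrared bound to an estimate on two adjacent layers. Section~\ref{s:clt} quotes the general limit theorems needed for the walk. Section~\ref{s:infrared} contains the main step, the proof of the two-layer estimate. In Section~\ref{s:check} we verify the hypotheses of the quoted theorems.

\subsection{The ice model}

An \emph{ice configuration}, or Eulerian orientation, of a graph with even degrees is a function $\omega$ on ordered pairs of neighbours such that
\begin{equation}\label{icerule}
\omega(u,v)=-\omega(v,u)\in\{-1,1\},\qquad \sum_{v\sim u}\omega(u,v)=0\quad\text{for all }u.
\end{equation}
We read $\omega(u,v)=1$ as an arrow from $u$ to $v$. On a finite graph all configurations get the same probability. Pauling \cite{P} introduced the model to describe the disorder of the protons in ice. On $\Z^2$ it is the uniform six-vertex model and on $\Z^3$ the twenty-vertex model.

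Non-rigorous theory predicts a \emph{Coulomb phase}: at large scales the arrows should look like white noise conditioned to have no divergence \cite{YA,H}. Their correlations should therefore decay like $|x|^{-d}$. This is not summable, but cancellations should keep the Fourier transform bounded near the origin. Its value at zero on a torus is the dielectric susceptibility of the model, which has been estimated by series expansion \cite{N}.

In $d=2$ the picture is established. The height function has logarithmic variance \cite{DHLRR}, and convergence to the Gaussian free field is proved in the recent preprint \cite{O}. In $d\ge3$ rigorous work has mostly concerned the entropy, see e.g.\ \cite{S,BBC}. For the related dimer model, long-range order of monomers is known \cite{Ta}. We know of no earlier bound of the predicted order on the fluctuations of the ice arrows in $d\ge3$. The classical route to infrared bounds, Gaussian domination \cite{FSS}, needs a Gaussian factor in the weights, and the ice model has none.

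\subsection{The random walk}

Given an ice configuration $\omega$ of $\Z^d$, let $X(t)$ be the continuous time Markov chain with $X(0)=0$ which jumps from $x$ to a neighbour $y$ at rate
\begin{equation}\label{rates}
1+\omega(x,y).
\end{equation}
It picks one of the $d$ outgoing arrows uniformly and follows it. This is one of the basic examples of a random walk in a divergence-free drift field \cite[Section 1.4]{T2}. The expected behaviour depends on the dimension \cite[Example 3]{T3}:
\begin{itemize}
\item[--] In $d=2$ the variance of $X(t)$ is conjectured to be of order $t\sqrt{\log t}$.
\item[--] In $d\ge3$ it should be of order $t$, with a Gaussian limit.
\end{itemize}
Kozma and T\'oth \cite{KT} proved the central limit theorem (CLT) for all divergence-free drifts which satisfy an infrared condition, the $H_{-1}$-condition. T\'oth \cite{T1} obtained the quenched CLT under a slightly stronger assumption. What is missing for the ice model is a verification of these conditions. The informal list of examples in \cite{T3} asserts that the $H_{-1}$-condition holds for $d\ge3$, but gives no proof, and we are not aware of one elsewhere. We prove both conditions for all $d\ge3$.

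\section{Formal setup and results}\label{s:results}

\subsection{The ice model}

Throughout, $L\ge4$ is even. Sample $\omega$ uniformly on the torus $(\Z/L\Z)^d$ and write $\omega_l(x):=\omega(x,x+e_l)$, $l=1,\dots,d$. By arrow reversal these variables have mean zero. The \emph{structure factor} is
\[
S_{L,l}(p):=L^{-d}\,\E\Big|\sum_x e^{ip\cdot x}\omega_l(x)\Big|^2,\qquad p\in\tfrac{2\pi}{L}\Z^d .
\]

We also consider \emph{hexagonal ice}, the lattice of ordinary ice. Stack $L$ copies of a periodic honeycomb lattice cyclically. Join consecutive copies by vertical edges, placed alternately at the black and at the white vertices. The resulting graph is $4$-regular. Embed it with edges of unit length, the layers being puckered. The \emph{polarization} $P\in\R^3$ is the sum of all arrows, regarded as vectors.

\begin{theorem}\label{thm:ir}
\begin{enumerate}
\item[(1)] Let $d\ge2$. If $\cos p_n\ge0$ for at least one $n\ne l$, then
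\begin{equation}\label{ir}
S_{L,l}(p)\le 32d^2 .
\end{equation}
In particular, the flux $W_l:=\sum_{x:\,x_l=0}\omega_l(x)$ satisfies $\E W_l^2\le32d^2L^{d-2}$.
\item[(2)] For hexagonal ice with $M$ vertices and any horizontal unit vector $u$,
\[
\E(u\cdot P)^2\le192\,M .
\]
\end{enumerate}
\end{theorem}

Let $\Omega$ be the compact space of ice configurations of $\Z^d$, with the shifts $\tau_z$, $z\in\Z^d$. From now on $\mu$ is \emph{any} weak limit point of the torus measures as $L\to\infty$. It is shift-invariant. For a shift-invariant probability $\nu$ on $\Omega$, define the spectral measures $\wh C^\nu_l$ on $(\R/2\pi\Z)^d$ by
\[
C_l^\nu(x):=\int\omega_l(0)\omega_l(x)\,\dd\nu=\int e^{ip\cdot x}\,\wh C^\nu_l(\dd p).
\]
They are probability measures. Put $Q:=(-\pi/2,\pi/2)^d$.

\begin{corollary}\label{cor:ir}
Let $d\ge2$. On $Q$ the measure $\wh C^\mu_l$ has a density bounded by $32d^2(2\pi)^{-d}$. Moreover, $\wh C^\mu_l$ has no atoms. Thus there is no long-range order of the arrows at any wave vector:
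\[
\lim_{R\to\infty}R^{-d}\sum_{|x|\le R}C_l^\mu(x)^2=0 .
\]
\end{corollary}

\subsection{The random walk}

Let $\cE:=\{k\in\Z^d:|k|=1\}$ and $v_k(\omega):=\omega(0,k)$ for $k\in\cE$. A \emph{stream tensor} is a family of functions $h_{k,k'}:\Omega\to\R$, $k,k'\in\cE$, which almost surely satisfies
\begin{equation}\label{stream}
h_{k',k}=h_{-k,k'}\circ\tau_k=h_{k,-k'}\circ\tau_{k'}=-h_{k,k'},
\qquad v_k=\sum_{k'\in\cE}h_{k,k'} .
\end{equation}
In $d=3$ this is a stationary vector potential for the arrows.

\begin{proposition}\label{prop:stream}
For $d\ge3$ there is a stream tensor which belongs to $L^q(\mu)$ for every $q<d$.
\end{proposition}

Write $\E_\omega$ for expectation over the walk \eqref{rates} with $\omega$ fixed. Our main result on the walk is the following.

\begin{theorem}\label{thm:clt}
Let $d\ge3$. For almost every ergodic component $\nu$ of $\mu$ the following hold.
\begin{enumerate}
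\item[(1)] The limits
\[
\sigma^2_{ln}:=\lim_{t\to\infty}t^{-1}\int\E_\omega\big(X_l(t)X_n(t)\big)\,\dd\nu(\omega)
\]
exist and are finite, and $\sigma^2\ge2I$.
\item[(2)] As $N\to\infty$, the finite dimensional distributions of $t\mapsto N^{-1/2}X(Nt)$, given $\omega$, converge in $\nu$-probability to those of Brownian motion with covariance $\sigma^2$.
\item[(3)] For $\nu$-almost every $\omega$, the law of $t^{-1/2}X(t)$ given $\omega$ converges to the centred Gaussian law with covariance $\sigma^2$.
\end{enumerate}
\end{theorem}

\begin{remarks}
(1) In \cite{T2} the torus measures are taken to have a unique ergodic limit. We neither prove nor use this. If it holds, then $\nu=\mu$. In any case the quenched CLT holds for $\mu$-almost every $\omega$, with a finite, non-degenerate, shift-invariant covariance.

(2) Theorem~\ref{thm:ir} is the upper half of the Coulomb phase prediction. We do not prove a matching lower bound, nor a Gaussian limit for the arrow field itself.

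(3) The proof needs mirrors which contain no vertices. For this reason it does not cover the vertical polarization of hexagonal ice, or the diamond lattice.
\end{remarks}

\section{Spaces and operators}\label{s:operators}

\subsection{Stacks}

Both lattices in Theorem~\ref{thm:ir} are of the following form. Let $H$ be a finite simple graph. Let $U_0,U_1$ be sets of its vertices such that
\begin{equation}\label{cover}
\text{each edge of $H$ has an endpoint in $U_0$ and an endpoint in $U_1$.}
\end{equation}
The \emph{stack} $G$ has the vertices $(x,j)$, with $x$ a vertex of $H$ and $j\in\Z/L\Z$. Each layer $j$ is a copy of $H$, whose edges we call horizontal. In addition, a vertical edge joins $(x,j)$ to $(x,j+1)$ whenever $x\in U_{j\bmod2}$. We assume that all degrees of $G$ are even and at most $2r$.

For the torus, $H=(\Z/L\Z)^{d-1}$, both $U_0$ and $U_1$ are the whole vertex set, and $r=d$. For hexagonal ice, $H$ is the honeycomb lattice, $U_0$ and $U_1$ are its colour classes, and $r=2$.

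Give each edge $f=(x,y)$ of $H$ a reference direction, and fix a complex function $g$ on these edges. For a uniform ice configuration $\omega$ of $G$ put
\[
A_j:=\sum_{f=(x,y)}g(f)\,\omega\big((x,j),(y,j)\big),
\qquad \|g\|^2:=\sum_f|g(f)|^2 .
\]

\subsection{The transfer matrix}

The next proposition expresses reflection positivity. Its proof is a version of the standard spectral representation of two-point functions, cf.\ \cite[Section 5]{ADC}.

\begin{proposition}\label{prop:rp}
Let $K:=L^{-1}\sum_j\E|A_{j+1}-A_j|^2$. For $p\in\frac{2\pi}{L}\Z$ with $\cos p\ge0$,
\[
L^{-1}\,\E\Big|\sum_je^{ipj}A_j\Big|^2\le K .
\]
Moreover, $L^{-1}\sum_j\E|A_j|^2\le K/2$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the disjoint union of $\Sigma_0:=\{-1,1\}^{U_0}$ and $\Sigma_1:=\{-1,1\}^{U_1}$. An element of $\Sigma$ lists the vertical arrows between two layers, upward arrows being positive. We extend it by zero to the other vertices of $H$.

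For $\xi\in\Sigma_s$ and $\xi'\in\Sigma_{1-s}$, let $\cO(\xi,\xi')$ be the set of orientations $\eta$ of $H$ with $\sum_{y\sim x}\eta(x,y)=\xi(x)-\xi'(x)$ for all $x$. These are the states of a layer which the ice rule allows when $\xi$ lies below it and $\xi'$ above. If $\xi$ and $\xi'$ belong to the same $\Sigma_s$, put $\cO(\xi,\xi'):=\emptyset$. Define two matrices indexed by $\Sigma$:
\[
T(\xi,\xi'):=|\cO(\xi,\xi')|,\qquad
B(\xi,\xi'):=\sum_{\eta\in\cO(\xi,\xi')}\sum_fg(f)\eta(f).
\]
The map $\eta\mapsto-\eta$ is a bijection from $\cO(\xi,\xi')$ to $\cO(\xi',\xi)$. Hence $T$ is real symmetric and $B$ is antisymmetric.

Put $c(j):=L^{-1}\sum_{j'}\E\big(A_{j'}\overline{A_{j'+j}}\big)$. The trace of $T^L$ counts each ice configuration twice, once for each parity of the starting layer. The shift by two layers is an automorphism of $G$. Therefore
\[
c(j)=\frac{\Tr\big(B\,T^{j-1}\,\overline B\,T^{L-1-j}\big)}{\Tr T^L},\qquad 1\le j\le L-1,
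\]
where $\overline B$ is the entrywise conjugate.

Take a real orthonormal eigenbasis of $T$, with eigenvalues $|\lambda_1|\ge|\lambda_2|\ge\cdots$. In this basis $B$ is still antisymmetric, so the numerator equals
\[
-\sum_{a<b}|B_{ab}|^2\big(\lambda_b^{j-1}\lambda_a^{L-1-j}+\lambda_a^{j-1}\lambda_b^{L-1-j}\big).
\]
Terms with $\lambda_a=0$ vanish. For every other term, place the mass $|B_{ab}|^2\lambda_a^{L-2}/\Tr T^L$ at the point $\lambda_b/\lambda_a$. Since $L$ is even, this defines a positive measure $m$ on $[-1,1]$, and
\begin{equation}\label{spectral}
c(j)=-\int\big(\rho^{j-1}+\rho^{L-1-j}\big)\,m(\dd\rho),\qquad1\le j\le L-1 .
\end{equation}
In particular $c$ is real, $c(j)=c(L-j)$, and $0\le m([-1,1])\le-c(1)$. As $K=2c(0)-2c(1)$, we get $c(0)\le K/2$. This is the second claim.

By \eqref{spectral},
\begin{equation}\label{fourier}
L^{-1}\,\E\Big|\sum_je^{ipj}A_j\Big|^2=c(0)-2\int\Phi(\rho)\,m(\dd\rho),
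\qquad \Phi(\rho):=\sum_{j=1}^{L-1}\rho^{j-1}\cos pj .
\end{equation}
We claim that $\Phi\ge-1$ on $[-1,1]$. This is clear if $\rho=\cos p=1$. Otherwise $\rho e^{ip}\ne1$, and summing the geometric series with $e^{ipL}=1$ gives
\[
1+\Phi(\rho)=\frac{1-\rho+\rho^2-\rho^{L-1}+(1-2\rho+\rho^L)\cos p}{|1-\rho e^{ip}|^2}.
\]
The numerator is affine in $\cos p\in[0,1]$. Its values at $\cos p=0$ and at $\cos p=1$ are
\[
(1-\rho)+\rho^2(1-\rho^{L-3})\qquad\text{and}\qquad(1-\rho)^2+(1-\rho)(1-\rho^{L-1}).
\]
Both are non-negative, which proves the claim. So \eqref{fourier} is at most $c(0)-2c(1)\le K$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:rp} alone cannot give Theorem~\ref{thm:clt}. Its inequalities also hold for the Manhattan lattice, in which whole lines are oriented independently, and there the $H_{-1}$-condition fails in $d=3$ \cite[Section 1.4]{T2}. The point is to prove $K=O(\|g\|^2)$.
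\end{remark}

\section{CLT for random walks in divergence-free drift fields}\label{s:clt}

We quote the results of \cite{KT} and \cite{T1} in the form needed here. Put $\wh D(p):=\sum_{l=1}^d(1-\cos p_l)$.

\begin{theorem*}[KT]
Let $\nu$ be a shift-invariant, ergodic probability on $\Omega$ which satisfies the $H_{-1}$-condition
\begin{equation}\label{hminus}
\sum_{l=1}^d\int\frac{\wh C^\nu_l(\dd p)}{\wh D(p)}<\infty .
\end{equation}
Then statements (1) and (2) of Theorem~\ref{thm:clt} hold for $\nu$. If in addition there is a centred stream tensor in $L^q(\nu)$ for some $q>2$, then statement (3) holds too.
\end{theorem*}

The first assertion is \cite[Theorem 1]{KT} and the second is \cite[Theorem 1]{T1}. These theorems concern bounded, doubly stochastic jump rates whose symmetric part is bounded below. By \eqref{icerule}, the rates \eqref{rates} are doubly stochastic with symmetric part $1$. The $H_{-1}$-condition is stated there for the local drift. Its $l$-th component is $\omega_l(0)+\omega_l(-e_l)$, whose spectral measure is at most $4\wh C_l^\nu$. Condition \eqref{hminus} also excludes an atom at $p=0$, so the mean drift is zero.

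\section{Infrared bounds}\label{s:infrared}

\begin{proposition}\label{prop:layer}
For every stack, every $g$ and every $j$,
\[
\E|A_{j+1}-A_j|^2\le32r^2\|g\|^2 .
\]
\end{proposition}

After renumbering the layers, and exchanging $U_0$ and $U_1$ if necessary, we may take $j=0$.

Two known devices enter the proof. Random pairings, which split an Eulerian orientation into reversible circuits, go back to \cite{S,MW}; see also \cite{CLL}. Superposing a configuration on its mirror image is familiar for random currents \cite[Appendix D]{A}, and reflection inequalities for dimers have recently been proved by switching paths \cite{HLRU}. What we add is the absorption estimate of Lemma~\ref{lem:absorb}.

\subsection{Folding}

The reflection $\theta(x,j):=(x,1-j)$ is an automorphism of $G$. It exchanges $V^+$, the union of the layers $1,\dots,L/2$, with its complement. Let $E^+$ be the set of edges with at least one endpoint in $V^+$. Those with exactly one are called \emph{mirror edges}. They are the vertical edges between layers $0$ and $1$ and between layers $L/2$ and $L/2+1$. The map $\theta$ swaps the two endpoints of each mirror edge.

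The function $\omega^\theta(u,v):=\omega(\theta u,\theta v)$ is again an ice configuration. Let
\[
D:=\{f\in E^+:\ \omega^\theta\text{ and }\omega\text{ orient $f$ in opposite ways}\}.
\]
Every mirror edge belongs to $D$. The flow $(\omega-\omega^\theta)/2$ has no divergence, equals $\omega$ on $D$, and vanishes on $E^+\setminus D$. Hence at each $v\in V^+$ the set $D$ has equally many incoming and outgoing arrows, say $\kappa_v\le r$ of each.

Given $\omega$, choose at each $v\in V^+$ one of the $\kappa_v!$ ways to pair the incoming edges of $D$ with the outgoing ones, uniformly and independently. Following the pairs splits $D$ into directed trails, which we call \emph{strands}. A strand is either closed and contains no mirror edge, or it starts and ends with a mirror edge and contains no others.

Let $\cG$ be the $\sigma$-field generated by $D$, by the pairings regarded as matchings of undirected edges, and by the arrows on $E^+\setminus D$. It determines the strands up to their directions.

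\begin{lemma}\label{lem:signs}
Given $\cG$, the directions of the strands are independent and uniform.
\end{lemma}

\begin{proof}
Fix a possible value of the data generating $\cG$, and choose a direction for each strand. This orients $E^+$. Orient the remaining edges by setting $\omega(\theta u,\theta v)=-\omega(u,v)$ for edges $uv\in D$ and $\omega(\theta u,\theta v)=\omega(u,v)$ for edges $uv\in E^+\setminus D$. On mirror edges the first rule holds automatically.

At each $v\in V^+$ the arrows of $D$ are balanced, because they are paired. The other arrows at $v$ are balanced because they were so in the configuration that produced the data. So the ice rule holds at $v$ and at $\theta v$.

Thus the outcomes consistent with the data correspond bijectively to the choices of directions. Each has probability $Z^{-1}\prod_{v\in V^+}1/\kappa_v!$, where $Z$ is the number of ice configurations. This number depends only on $D$.
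\end{proof}

\subsection{Absorption at the mirror}

For a strand $\gamma$, let $N(\gamma)$ be the number of its horizontal edges in layer $1$. For such an edge $f$, put $N_f:=N(\gamma)$. If a horizontal edge $f$ of layer $1$ is not in $D$, put $N_f:=0$.

\begin{lemma}\label{lem:absorb}
For every horizontal edge $f$ of layer $1$ we have $\E N_f\le8r^2$.
\end{lemma}

\begin{proof}
Call the vertices $(x,1)$ with $x\in U_0$ \emph{gates}. Each gate $w$ is joined to $\theta w$ by a mirror edge, which we denote by $f_w$.

Let $f=uv$. We work on the event $f\in D$, and all counts below are zero off this event. Let $\gamma$ be the strand through $f$. Explore it from $f$ towards $v$: move along $f$ to $v$, and at each vertex continue along the edge paired with the one just used. Stop on entering a mirror edge or on returning to $f$. Let $\Gamma_v$ be the set of gates visited. It is $\cG$-measurable. The exploration follows the arrows if $\omega(u,v)=1$, and runs against them otherwise.

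Call a gate $w$ \emph{open} if $\omega(w,\theta w)=\omega(u,v)$. We estimate the number of open gates in $\Gamma_v$ in two ways.

First condition on $\omega$, which determines the open gates, and reveal the pairing at a vertex only when the exploration first arrives there. Suppose it arrives for the first time at an open gate $w$. Of the arrival edge and $f_w$, one is incoming at $w$ and the other is outgoing, and both lie in $D$. The pairing at $w$ is still uniform. So these two edges are paired with probability $1/\kappa_w\ge1/r$, and in that case the exploration stops. The number of open gates visited is therefore dominated by a geometric variable, and
\begin{equation}\label{open}
\E\,\#\{w\in\Gamma_v:\ w\text{ is open}\}\le r .
\end{equation}

Now condition on $\cG$ instead. If $f_w\notin\gamma$, then $f_w$ and $f$ lie on different strands. By Lemma~\ref{lem:signs}, $w$ is then open with conditional probability exactly $1/2$. Together with \eqref{open} this gives
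\[
\E\,\#\{w\in\Gamma_v:\ f_w\notin\gamma\}\le2r .
\]
The same bound holds for the set $\Gamma_u$ obtained by exploring towards $u$.

Every gate visited by $\gamma$ lies in $\Gamma_u\cup\Gamma_v$, and at most two gates have $f_w\in\gamma$. So the expected number of gates visited by $\gamma$ is at most $4r+2$. By \eqref{cover}, each horizontal edge of layer $1$ has a gate as an endpoint. A gate meets at most $2r-1$ horizontal edges. Hence
\[
\E N_f\le(2r-1)(4r+2)<8r^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:layer}]
Identify the edges of $H$ with the horizontal edges of layer $1$. Since $\theta$ exchanges layers $0$ and $1$,
\[
A_1-A_0=\sum_fg(f)\big(\omega(f)-\omega^\theta(f)\big)=2\sum_\gamma a_\gamma,
\qquad a_\gamma:=\sum_{f\in\gamma}g(f)\omega(f),
\]
where $f$ runs only over horizontal edges of layer $1$. Reversing $\gamma$ changes the sign of $a_\gamma$. By Lemma~\ref{lem:signs}, the $a_\gamma$ are independent and centred given $\cG$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:absorb} give
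\begin{align*}
\E|A_1-A_0|^2=4\,\E\sum_\gamma|a_\gamma|^2
&\le4\,\E\sum_\gamma N(\gamma)\sum_{f\in\gamma}|g(f)|^2\\
&=4\sum_f|g(f)|^2\,\E N_f\le32r^2\|g\|^2.\qedhere
\end{align*}
\end{proof}

\subsection{The structure factor}

\begin{proof}[Proof of Theorem~\ref{thm:ir}]
(1) View the torus as a stack in direction $n$. Let $p'$ be $p$ with the coordinate $p_n$ deleted. Take $g=e^{ip'\cdot x}$ on the edges $(x,x+e_l)$ of $H$, and $g=0$ on the other edges. Then $\|g\|^2=L^{d-1}$ and
\begin{equation}\label{SA}
S_{L,l}(p)=L^{-d}\,\E\Big|\sum_je^{ip_nj}A_j\Big|^2 .
\end{equation}
Propositions~\ref{prop:rp} and~\ref{prop:layer} give \eqref{ir}. By the ice rule the flux is the same through all $L$ parallel cross-sections. So $\sum_x\omega_l(x)=LW_l$, and the bound on $W_l$ is the case $p=0$.

(2) Let $g(f)$ be the scalar product of $u$ with the edge vector of $f$. This is the same in all layers. Vertical edges do not contribute to $u\cdot P$, so $u\cdot P=\sum_jA_j$. The graph $H$ has $3M/(2L)$ edges, and $|g|\le1$. The two propositions, with $r=2$ and $p=0$, give $\E(u\cdot P)^2\le128L\|g\|^2\le192M$.
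\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ir}]
Consider the probability measures $L^{-d}\sum_pS_{L,l}(p)\delta_p$ on $(\R/2\pi\Z)^d$. Their Fourier coefficients are the torus correlations $\E\,\omega_l(0)\omega_l(x)$. Hence they converge weakly to $\wh C^\mu_l$ along the subsequence which defines $\mu$. Integrate a non-negative continuous function supported in $Q$, apply \eqref{ir}, and pass to the limit in the Riemann sums. This gives the bound on the density.

Next fix $n\ne l$ and average \eqref{SA} over $p_n$. Parseval's identity, the second claim of Proposition~\ref{prop:rp} and Proposition~\ref{prop:layer} give $L^{-1}\sum_{p_n}S_{L,l}(p)\le16d^2$ for every $p'$. In the limit, the image of $\wh C^\mu_l$ under $p\mapsto p'$ has a bounded density. So $\wh C_l^\mu$ has no atoms. The last assertion is then Wiener's lemma.
\end{proof}

\section{Checking the $H_{-1}$-condition}\label{s:check}

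From now on $d\ge3$. In these dimensions a bound on the structure factor implies the $H_{-1}$-condition. The same reduction is used for self-repelling walks in \cite[Section 5]{HTV}, where the bound comes from the Brascamp--Lieb inequality.

On $Q$ the function $\wh D(p)$ is comparable to $|p|^2$, and outside $Q$ it is at least $1$. By Corollary~\ref{cor:ir},
\begin{equation}\label{hmu}
\int\frac{\wh C^\mu_l(\dd p)}{\wh D(p)}\le1+\frac{32d^2}{(2\pi)^d}\int_Q\frac{\dd p}{\wh D(p)}<\infty .
\end{equation}
For the quenched CLT we need a little more.

\begin{proof}[Proof of Proposition~\ref{prop:stream}]
For functions $F$ on $\Omega$ put $\nabla_kF:=F\circ\tau_k-F$ and $\Delta:=\sum_{k\in\cE}\nabla_k$. Norms below are taken with respect to $\mu$, and $C$ denotes constants depending only on $d$. Let
\[
b_{k,k'}:=\nabla_kv_{k'}-\nabla_{k'}v_k=v_k+v_{k'}\circ\tau_k-v_k\circ\tau_{k'}-v_{k'}
\]
be the circulation around a plaquette. Since $v_{-k}\circ\tau_k=-v_k$, it has the symmetries in \eqref{stream}. Since $\sum_{k'}v_{k'}=0$, it satisfies $\sum_{k'}b_{k,k'}=-\Delta v_k$. Define
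\begin{equation}\label{hdef}
h_{k,k'}:=\int_0^\infty e^{t\Delta}b_{k,k'}\,\dd t .
\end{equation}

To prove convergence, consider $F_t:=e^{t\Delta}\nabla_kv_{k'}$. For $t\le1$ we have $|F_t|\le2$, so let $t\ge1$. The operator $e^{t\Delta}$ averages the shifts against the heat kernel $\mathsf p_t$ of simple random walk. Therefore
\[
\|F_t\|_\infty\le\sum_x|\mathsf p_t(x+k)-\mathsf p_t(x)|\le Ct^{-1/2}.
\]
The last inequality holds because $\mathsf p_t$ is a product of unimodal one-dimensional kernels with maximum $O(t^{-1/2})$.

If $k'=\pm e_l$, then $v_{k'}$ has spectral measure $\wh C^\mu_l$. By Corollary~\ref{cor:ir},
\[
\|F_t\|_2^2=\int|e^{ip\cdot k}-1|^2e^{-4t\wh D(p)}\,\wh C^\mu_l(\dd p)
\le C\int_Q|p|^2e^{-4t\wh D(p)}\,\dd p+4e^{-4t}\le Ct^{-1-d/2}.
\]
For $q\ge2$, interpolation yields
\[
\|F_t\|_q\le\|F_t\|_2^{2/q}\,\|F_t\|_\infty^{1-2/q}\le Ct^{-\frac12-\frac d{2q}} .
\]
This is integrable at infinity when $q<d$. So \eqref{hdef} converges in $L^q(\mu)$ for these $q$.

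The operator $e^{t\Delta}$ commutes with the shifts, so $h$ inherits the symmetries of $b$. Finally, in $L^2(\mu)$,
\[
\sum_{k'}h_{k,k'}=-\int_0^\infty e^{t\Delta}\Delta v_k\,\dd t=v_k-\lim_{t\to\infty}e^{t\Delta}v_k=v_k ,
\]
because the spectral measure of $v_k$ has no atom at $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Let $\mu=\int\nu\,\alpha(\dd\nu)$ be the ergodic decomposition. Comparing Fourier coefficients gives $\wh C^\mu_l=\int\wh C^\nu_l\,\alpha(\dd\nu)$. By \eqref{hmu} and Tonelli's theorem, \eqref{hminus} holds for $\alpha$-almost every $\nu$.

Take $q=5/2<d$, and let $h$ be the tensor \eqref{hdef}. For $\alpha$-almost every $\nu$, it belongs to $L^q(\nu)$ and satisfies \eqref{stream} $\nu$-almost surely. It is also centred under almost every $\nu$. Indeed, it is an $L^2(\mu)$-limit of sums of gradients, so its conditional expectation given the shift-invariant $\sigma$-field vanishes. Theorem KT therefore applies to almost every $\nu$ and gives all three statements.
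\end{proof}

\end{document}
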